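\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\OO}{\mathrm O}
\newcommand{\bk}{\mathbf k}
\newcommand{\bP}{\mathbf P}
\newcommand{\bh}{\mathbf h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sL}{\mathscr L}
\newcommand{\sT}{\mathscr T}
\newcommand{\sG}{\mathscr G}
\newcommand{\cD}{\mathcal D}
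\newcommand{\sg}{\mathsf g}
\newcommand{\sv}{\mathsf v}
\allowdisplaybreaks

\title{KPZ equation from ASEP plus strong speed-change drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study exclusion on a ring of $N$ sites with symmetric speed $N^2$, a constant asymmetry, and a drift of speed $N^\alpha$ given by an arbitrary local function. The invariant measures are unknown. Yang derived the KPZ equation from this model for $\alpha=1$. We derive it for every $\alpha<2$ and every continuous initial profile, when the constant asymmetry lies in a critical window whose center is a polynomial in the drift strength. The usual asymmetry $N^{3/2}$ lies in this window for all $\alpha\le3/2$, and under Yang's hypothesis on the flux for all $\alpha\le7/4$. The main step is a bound on the renormalized Kolmogorov equation at every order of perturbation theory.
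\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The Kardar--Parisi--Zhang equation \cite{KPZ} on $\T=\R/\Z$, with coupling $\beta\in\R$ and space-time white noise $\xi$, is
\begin{equation}\label{eq:kpz}
\partial_t\bh=\tfrac12\partial_X^2\bh-\tfrac\beta2|\partial_X\bh|^2+\xi .
\end{equation}
We use its Cole--Hopf solution. Put $w_\beta(a)=(1-e^{-\beta a})/\beta$ and $w_0(a)=a$. Then $\bh$ is defined by requiring that $\mathbf W=w_\beta(\bh)$ solve the It\^o equation
\begin{equation}\label{eq:she}
\partial_t\mathbf W=\tfrac12\partial_X^2\mathbf W+(1-\beta\mathbf W)\xi .
\end{equation}

Most derivations of \eqref{eq:kpz} from particle systems use an exact linearization or an explicit invariant measure. Yang \cite{Y} considered the following model, which has neither. Spins $\eta_x=\pm1$ sit on $\T_N=\Z/N\Z$. Given a local function $\fd$ with translates $\fd_y$, the spins at $y,y+1$ make the exchanges $-+\to+-$ and $+-\to-+$ at the respective speeds
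\[
\tfrac12\big(N^2+N^2\gamma+N^\alpha\fd_y\big)\qquad\text{and}\qquad\tfrac12\big(N^2-N^2\gamma-N^\alpha\fd_y\big).
\]
Yang takes $\gamma=N^{-1/2}$ and proves convergence of the height function for $\alpha=1$, from data that converge in every H\"older norm of exponent below $1/2$. He sketches an extension to $\alpha<5/4$, explains an obstruction at $5/4$, and states a prediction for $\alpha\le3/2$.

We prove convergence for \emph{every $\alpha<2$}, every $\fd$ and every continuous initial profile. In outline, the results are these.
\begin{enumerate}
\item There are numbers $\sg_1,\sg_2,\dots$, depending only on $\fd$, such that with $\e=N^{\alpha-2}$ the limit is \eqref{eq:kpz} with
\[
\beta=\lim_{N\to\infty}N^{1/2}\big(\gamma-\sg_1\e-\sg_2\e^2-\dots-\sg_K\e^K\big)
\]
whenever this limit is finite. Here $K$ depends only on $\alpha$.
\item For $\gamma=N^{-1/2}$ this covers the whole predicted range $\alpha\le3/2$.
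\item The theorem in \cite{Y} is stated under a normalization that amounts to $\sg_1=0$. Under it, the choice $\gamma=N^{-1/2}$ gives $\beta=1$ for all $\alpha<7/4$. An example shows that $7/4$ cannot be improved.
\end{enumerate}

\subsection{Background}
For $\fd=0$ the KPZ limit is due to Bertini and Giacomin \cite{BG}, who used G\"artner's transform \cite{G}. Dembo and Tsai \cite{DT} extended this approach to some longer jumps. Huang, Matetski and Weber \cite{HMW} reproved the case $\fd=0$ on the ring with regularity structures. Gradient models with product invariant measures are treated near stationarity in \cite{GJ,GJS,GP}, and a class of them far from stationarity in \cite{Y23}. Gon\c calves, Ricciuti and Sch\"utz \cite{GRS} treat a stationary model with an explicit non-product invariant measure. For continuum models see \cite{HQ,HX}. The closest earlier work is \cite{Y}.

\subsubsection{Why a drift beyond $N^{3/2}$ is admissible}
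Our main interest is the range $\alpha>3/2$, where the drift exceeds the usual weakly asymmetric scale by a power of $N$. Expand the growth velocity in the slope of the interface. The constant and linear terms are removed by a moving frame, and the quadratic term can be offset by $\gamma$. The cubic term is marginal under diffusive scaling, as is well known in physics \cite{DS}, so any polynomially small coefficient should make it invisible. The difficulty is that this velocity is an average under an unknown measure. Its curvature is needed to precision $\mathrm o(N^{-1/2})$, and the number of orders in $\e$ that matter grows without bound as $\alpha\uparrow2$.

\subsubsection{Methods}
From \cite{Y23,Y} we take the plan of writing a stopped mild equation for the G\"artner transform and removing its error term by a Boltzmann--Gibbs principle. Our proof of that principle is different, and uses no entropy estimate.
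\begin{enumerate}
\item We expand the semigroup around symmetric exclusion. Each coefficient maps polynomials in the spins to polynomials.
\item We choose counterterms so that each coefficient has the size predicted by scaling. Fixing counterterms along a flow in scale is the idea of the renormalization group; see \cite{P}, and \cite{KM,Du} for singular SPDEs. Duch \cite{Du} also organizes the flow by cumulants. The gain in one step of our flow comes from the mechanism behind the second-order Boltzmann--Gibbs principle of \cite{GJ}.
\item We use a truncation of the expansion as a corrector in Dynkin's formula.
\end{enumerate}
To reach continuous data, we show that the model obeys a comparison principle up to a negligible error, although it need not be attractive.

\subsection{The ends of the range}
The theorem cannot hold as stated at $\alpha=2$. There the choice $\fd=\frac12(\eta_1-\eta_0)$ doubles the symmetric speed, which changes the diffusion coefficient. We prove nothing when the expression for $\beta$ diverges. As in \cite{Y}, we work on the ring at half filling.

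\section{The model and main results}\label{s:model}
From now on $N$ is even and time is microscopic, so all speeds above are divided by $N^2$. A \emph{height} is a function $h:\Z\to\R$ whose increments $\eta_x=h(x)-h(x-1)$ lie in $\{\pm1\}$ and are $N$-periodic. Put $\fs_y=\frac12(\eta_{y+1}-\eta_y)$. The \emph{flip} $h^y$ adds $2\fs_y$ to $h$ on $y+N\Z$, which exchanges $\eta_y$ and $\eta_{y+1}$. Write $D_yf(h)=f(h^y)-f(h)$. Fix a function $\fd$ of $(\eta_x)_{|x|\le\mathfrak l}$, with $\mathfrak l\ge1$. The process $h_t$ has generator
\begin{equation}\label{eq:gen}
\sL=S+\gamma A_0+\e A_1,\qquad S=\tfrac12\sum_{y\in\T_N}D_y,\quad A_0=\tfrac12\sum_{y\in\T_N}\fs_yD_y,\quad A_1=\tfrac12\sum_{y\in\T_N}\fs_y\fd_yD_y .
\end{equation}
Thus the flip at $y$ has rate $\mathfrak c_y=\frac12(1+\fs_y(\gamma+\e\fd_y))$.

To define the constants, run the same dynamics on $\Z$ from the product measure $\PP^\sigma$ with mean spin $\sigma$. The mean growth velocity up to time $t$ is
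\begin{equation}\label{eq:J}
J_t(\sigma)=\frac1t\int_0^t\E^\sigma\Big[e^{s\sL}\big\{\fs_0^2(\gamma+\e\fd)\big\}\Big]\dd s .
\end{equation}
Iterating Duhamel's formula around $S$ turns \eqref{eq:J} into a formal power series in $(\gamma,\e)$. Its coefficients are polynomials in $\sigma$, computed from symmetric exclusion alone. Substitute $\gamma=\lambda+\sum_{k\ge1}\sg_k\e^k$, and let $J_t^{k,j}(\sigma)$ be the coefficient of $\e^k\lambda^j$.

\begin{prop}\label{p:const}
There is a unique sequence $(\sg_k)_{k\ge1}$ such that $\partial_\sigma^2J^{k,0}_t(0)\to0$ for every $k\ge1$ as $t=2^n\to\infty$. For this sequence and all $k\ge1$, the following limits exist along the same times:
\[
\sv_{k,j}=\lim\partial_\sigma J_t^{k,j}(0)\quad(j=0,1),\qquad \mathsf c_{k,j}=\lim J_t^{k,j}(0)\quad(j=0,1,2).
\]
\end{prop}

Uniqueness is clear, because $\sg_k$ enters $J^{k,0}_t$ only through the term $\frac12\sg_k(1-\sigma^2)$. In terms of the flux $\mathfrak j(\sigma)=\frac12\E^\sigma[\fd(1-\eta_0\eta_1)]$, we have $\sg_1=\mathfrak j''(0)$ and $\sv_{1,0}=\mathfrak j'(0)$.

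Now let $\alpha<2$, $\e=N^{\alpha-2}$ and $\gamma=\gamma_N$. Fix an integer $K$ with $K(2-\alpha)\ge3/2$, and set
\begin{equation}\label{eq:param}
\lambda=\gamma-\sum_{k=1}^K\sg_k\e^k,\qquad v=\sum_{k=1}^K\sum_{j=0}^1\sv_{k,j}\e^k\lambda^j,\qquad c=\frac\lambda2-\frac{\lambda^3}{24}+\sum_{k=1}^K\sum_{j=0}^2\mathsf c_{k,j}\e^k\lambda^j .
\end{equation}
Interpolating linearly in space, define
\[
\bh^N_t(X)=N^{-1/2}\big(h_{N^2t}(NX-vN^2t)-cN^2t\big).
\]

\begin{theorem}\label{t:main}
Let $\fd$ be any local function, let $\alpha<2$, and suppose that $N^{1/2}\lambda\to\beta\in\R$. Let the initial heights be deterministic and $N$-periodic, with $\bh^N_0\to\bh_0$ in $\mathscr C(\T)$. Then $\bh^N$ converges in law in $\mathscr D([0,1],\mathscr C(\T))$ to the solution of \eqref{eq:kpz} started from $\bh_0$.
\end{theorem}

\begin{corollary}\label{c:ladder}
Let $\gamma=N^{-1/2}$, with initial data as above. Let $k_*$ be the first index with $\sg_{k_*}\ne0$ and put $\alpha_*=2-1/(2k_*)$. If there is no such index, put $\alpha_*=2$.
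\begin{enumerate}
\item For $\alpha<\alpha_*$ the limit is \eqref{eq:kpz} with $\beta=1$. For $\alpha=\alpha_*<2$ it is \eqref{eq:kpz} with $\beta=1-\sg_{k_*}$.
\item Always $\alpha_*\ge3/2$. If $\mathfrak j''(0)=0$, then $\alpha_*\ge7/4$.
\item The function $\fd=3+\eta_{-1}-\eta_2+\eta_{-2}\eta_{-1}+\eta_{-1}\eta_2+\eta_2\eta_3$ has $\sg_1=0$ and $\sg_2=-7$. For it, $\beta$ jumps from $1$ to $8$ at $\alpha=7/4$.
\end{enumerate}
\end{corollary}

For $\alpha=1$ we have $Nv\to\mathfrak j'(0)$, and undoing the moving frame produces the transport term of \cite{Y}. The terms of order $\e^2$ in $c$ contribute a multiple of $N^{2\alpha-5/2}$ to the macroscopic growth speed. This is the effect anticipated in \cite{Y} at $\alpha=5/4$.

\subsection{Organization}
Sections \ref{s:notation} and \ref{s:outline} give notation and a sketch. Section \ref{s:main} deduces Theorem \ref{t:main} from four propositions. Sections \ref{s:bg} and \ref{s:props} prove them, using the all-order bounds of Theorem \ref{t:orders} and the tools of Section \ref{s:tools}. Section \ref{s:rg} proves Theorem \ref{t:orders} and Proposition \ref{p:const}. Sections \ref{s:tools} and \ref{s:rg} use only definitions from the preceding sections.

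\section{Notation}\label{s:notation}
\begin{itemize}
\item Constants in $\lesssim$ and $\OO(\cdot)$ may depend on the data of Theorem \ref{t:main} and on fixed degrees, orders and exponents. They do not depend on $N$, times, sites or configurations. A quantity is \emph{negligible} if it is $\OO(N^{-D})$ for all $D$. An event has \emph{very high probability} if its complement has negligible probability.
\item We write $a\prec b$ if, for every $\delta>0$, we have $|a|\lesssim N^\delta b$ up to a negligible error. For random $a$ this is required with very high probability.
\item Translations act on vectors by $\tau_x\rho=\rho_{\cdot+x}$ and on functions by $\tau_xf(h)=f(h(\cdot+x))$. Put $\Delta=\tau_1+\tau_{-1}-2$. Put $\nabla=\tau_1-1$ if $v\ge0$ and $\nabla=1-\tau_{-1}$ otherwise, so that $e^{tv\nabla}$ is an average of translations. Let $\partial_{\mathrm h}$ be the derivative under $h\mapsto h+a$, $a\in\R$. These operators commute with $S$, $A_0$ and $A_1$.
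\item We write $P_t=e^{tS}$, we write $p_t$ for $e^{t\Delta/2}$ and for its kernel, and $\ell_t=\lceil(1+t)^{1/2}\log^2N\rceil$.
\item For $\rho\in\mathbb C^{\T_N}$ let
\[
\|\rho\|=\max_I|I|^{-1/2}\Big|\sum_{x\in I}\rho_x\Big|,
\]
with the maximum over arcs $I\subseteq\T_N$. So $\|\rho\|\ge\|\rho\|_\infty$, and $\|\eta\|$ is the H\"older-$\frac12$ seminorm of $h$.
\item A \emph{polynomial} is a linear combination $f$ of monomials $\eta_\Lambda=\prod_{x\in\Lambda}\eta_x$ whose degree is bounded independently of $N$. It is defined for all particle numbers, and it extends multilinearly to all vectors. For $\rho\in[-1,1]^{\T_N}$ we have $f(\rho)=\E^\rho f$, the mean under the product measure with profile $\rho$. Put
\[
\|f\|=\sup\{|f(\rho)|:\rho\text{ real},\ \|\rho\|\le1\},\qquad[f]=\max_y\|D_yf\| .
\]
The induced norm of an operator on polynomials of degree at most $d$ is $\|\cdot\|_d$.
\item We write $F=\OO_*(b)$ if $F\prec b\|\eta\|^C$ for all configurations and some fixed $C$.
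\end{itemize}

\section{Sketch of the argument}\label{s:outline}
At time $t$ the height fluctuates on scale $t^{1/4}$ over distances $t^{1/2}$. Slopes are then of order $t^{-1/4}$, so a term $\sigma^q$ in the velocity has relative effect $t^{(3-q)/4}$. Once the terms with $q\le2$ are cancelled, each power of $\e$ should cost nothing, and each power of $\lambda$ should cost $t^{1/4}$. Theorem \ref{t:orders} says this.

The proof is an induction on the order. Let $X_t$ be the coefficient of the semigroup at the current order. By the semigroup property, $X_{Mt}$ is the sum of the $M$ operators $P_{it}X_tP_{(M-1-i)t}$ and of products of lower coefficients. We take $M\approx N^\delta$, so the products can be bounded crudely. If the terms with $q\le2$ are cancelled at time $t$, Lemma \ref{l:step} shows that $P_rX_tP_r$ is smaller than $X_t$ by the factor $t/r$. The sum over $i$ then costs only a logarithm. After boundedly many steps we reach any time below $N^2$ by a small power.

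Up to such times both $\e$ and $\lambda t^{1/4}$ are negative powers of $N$. A long truncation therefore solves the Kolmogorov equation to any polynomial accuracy. The error term in the equation for the G\"artner transform vanishes when $\e=0$. It thus carries a factor $\e$, which beats all the small losses.

\section{Proof of Theorem \ref{t:main}}\label{s:main}
Let $C_0\ge1$ be the constant of Theorem \ref{t:orders}, which depends only on $\mathfrak l$. Set
\[
\kappa=\min\{2-\alpha,\tfrac12\},\qquad\delta_0=\frac\kappa4,\qquad\delta_1=\frac{\delta_0}{100C_0},\qquad T=N^{2-\delta_0}.
\]
Then $\e,\gamma,v,c$ are $\OO(N^{-\kappa})$. Also set
\[
\mu=\operatorname{artanh}\lambda,\qquad\nu=\sqrt{1-\lambda^2},\qquad c_0(\lambda)=\frac{1-\nu}\mu=\frac\lambda2-\frac{\lambda^3}{24}+\OO(\lambda^5).
\]
Increasing $K$, or replacing the first two terms of $c$ by $c_0(\lambda)$, changes $\lambda,v,c$ by $\mathrm o(N^{-3/2})$. This does not affect the theorem, since the limit is continuous. We make this replacement and take $K\ge100/\delta_0$.

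\subsection{The evolution equation}
Assume at first that
\begin{equation}\label{eq:smooth}
\|\eta\|\lesssim1\quad\text{at time }0 .
\end{equation}
The process $\hat h_t=h_t-ct$ has generator $\hat{\sL}=\sL-c\partial_{\mathrm h}$. Denote its spin configuration by $\eta(t)$. Fix $B>\|\bh_0\|_\infty$, and let
\[
\cD=\{h:\|\eta\|\le N^{\delta_1},\ \|h\|_\infty\le BN^{1/2}\},\qquad\ft=\inf\{t:\hat h_t\notin\cD\}\wedge2N^2 .
\]
Let $W=w_\mu(h(0))$ and $Z=1-\mu W=e^{-\mu h(0)}$. Checking the four values of $(\eta_0,\eta_1)$ gives G\"artner's identity
\begin{equation}\label{eq:gartner}
\big(S+\lambda A_0-c_0(\lambda)\partial_{\mathrm h}\big)W=\tfrac\nu2\Delta W .
\end{equation}
Put $\sT=\frac\nu2\Delta+v\nabla$ and $\mathfrak F=(\hat{\sL}-\sT)W$. Write $W_t(x)=\tau_xW(\hat h_t)$, and similarly $Z_t(x)$ and $\mathfrak F_t(x)$. Let $\mathfrak m_t(x)$ be the Dynkin martingale of $W_t(x)$. These martingales are orthogonal. Up to time $\ft$ their jumps are $\OO(1)$, and
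\begin{equation}\label{eq:bracket}
\dd\langle\mathfrak m(x)\rangle_t=\big(1-\eta_x(t)\eta_{x+1}(t)+\mathrm o(1)\big)Z_t(x)^2\,\dd t .
\end{equation}
For $t\le\ft$, Duhamel's formula gives $W_t=Y_t+\Upsilon_t$, where
\begin{equation}\label{eq:mild}
Y_t=e^{t\sT}W_0+\int_0^{t\wedge\ft}e^{(t-s)\sT}\dd\mathfrak m_s,\qquad\Upsilon_t=\int_0^te^{(t-s)\sT}\mathfrak F_s\,\dd s .
\end{equation}

\begin{lemma}\label{l:Y}
Assume \eqref{eq:smooth}. For $p<\infty$ and $0\le t\le t+u\le2N^2$,
\[
\|Y_t(x)-Y_t(x')\|_{L^p}\lesssim|x-x'|^{1/2},\qquad\|Y_{t+u}(x-vu)-Y_t(x)\|_{L^p}\lesssim(1+u)^{1/4}.
\]
Moreover $\sup_t\|\nabla Y_t\|\prec1$, and the largest change of $h$ or $Y$ during a unit time interval is $\prec1$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:smooth}, \eqref{eq:hk3} and \eqref{eq:burk}. For the second, split $Y_{t+u}$ into $e^{u\sT}Y_t$ and a stochastic integral with bracket $\OO(u^{1/2})$. The kernel of $e^{u\sT}$ has mean displacement $vu$ and variance $\OO(u)$, so the first bound handles the first part. High moments and a union bound give $\|\nabla Y_t\|\prec1$ at all integer times. With very high probability no bond flips more than $\log^2N$ times in a unit interval. The remaining claims follow.
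\end{proof}

\subsection{Completing the proof}
The first three propositions below assume \eqref{eq:smooth}.

\begin{prop}[Boltzmann--Gibbs principle]\label{p:bg}
We have $\sup_{t\le\ft}\|\Upsilon_t\|_\infty\prec N^{1/2-\kappa/2}$.
\end{prop}

\begin{prop}\label{p:reg}
We have $\sup_{t\le\ft}\|\eta(t)\|\prec1$.
\end{prop}

\begin{prop}\label{p:limit}
Let $\mathbf Y^N_t(X)=N^{-1/2}Y_{N^2t}(NX-vN^2t)$ for $t\le2$. The pairs $(\mathbf Y^N,N^{-2}\ft)$ are tight. In any limit point $(\mathbf Y,\ft_\infty)$ the field $\mathbf Y$ is continuous. On an extension of the probability space, $\mathbf Y=w_\beta(\bh)$ on $[0,\ft_\infty]$, where $\bh$ solves \eqref{eq:kpz} from $\bh_0$.
\end{prop}

\begin{prop}[Comparison]\label{p:comp}
Let $h_0\le h'_0$ be periodic heights whose difference takes even values. The two processes can be coupled so that, with very high probability, $h_n\le h_n'$ for all integers $n\le N^2$.
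\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Assume \eqref{eq:smooth}. Since $N^{1/2}\mu\to\beta$, Proposition \ref{p:bg} shows that $w_\beta(\bh^N)-\mathbf Y^N\to0$ in probability, uniformly up to time $N^{-2}\ft$. By Proposition \ref{p:reg}, with very high probability the process can leave $\cD$ only through the bound on $\|h\|_\infty$. So in Proposition \ref{p:limit} the event $\ft_\infty\le1$ forces $\sup_{[0,1]\times\T}|\bh|\ge B$. The probability of this tends to $0$ as $B\to\infty$. The theorem follows under \eqref{eq:smooth}.

For general data, fix $a>0$ and a smooth $g$ with $\|g-\bh_0\|_\infty<a/2$. Round $N^{1/2}(g(x/N)\pm a)$ down to $h_0(x)+2\Z$. For large $N$ this gives heights $h^-_0\le h_0\le h^+_0$, and $h_0^\pm$ satisfy \eqref{eq:smooth}. Apply Proposition \ref{p:comp} twice and glue the couplings along $h$. Heights move by $\prec1$ in unit time, so with very high probability
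\[
\bh^{N,-}-\mathrm o(1)\le\bh^N\le\bh^{N,+}+\mathrm o(1).
\]
Let $N\to\infty$ and then $a\to0$. Both outer processes converge in law to the solution started from $\bh_0$, by the first part and Appendix \ref{a:she}. Any joint limit is an ordered pair with equal marginals, so its two members coincide. Hence $\bh^N$ has the same limit.
\end{proof}

\section{Homogenization and the Boltzmann--Gibbs principle}\label{s:bg}
\subsection{The expansion}\label{s:formal}
Treat $\e$ and $\lambda$ as formal variables, and put
\[
\gamma=\lambda+\sum_{k\ge1}\sg_k\e^k,\qquad v=\sum_{k\ge1,\,j\le1}\sv_{k,j}\e^k\lambda^j,\qquad c=c_0(\lambda)+\sum_{k\ge1,\,j\le2}\mathsf c_{k,j}\e^k\lambda^j .
\]
Let $\sG=\sL-v\nabla-c\partial_{\mathrm h}$ and $\bP_t=e^{t\sG}$, with either choice of $\nabla$. They act on functions of $\eta$ multiplied by bounded powers of $h(0)$, which span a finite-dimensional space. For $\bk=(k,j)$, a superscript $\bk$ denotes the coefficient of $\e^k\lambda^j$, and $|\bk|=k+j$. Thus $\bP^{\mathbf 0}_t=P_t$. Since $w_\mu(a+b)=w_\mu(a)+e^{-\mu a}w_\mu(b)$, we can write
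\[
\bP_tW=W+ZF_t,
\]
where the formal series $F_t$ depends only on $\eta$.

\begin{theorem}\label{t:orders}
Fix $\delta_0\in(0,1)$, $\bk=(k,j)$ and $d$. The following hold for $0\le t\le N^{2-\delta_0}$.
\begin{enumerate}[label=(\alph*)]
\item If $f$ is a polynomial of degree at most $d$ with $\|f\|\le1$, then $\bP^{\bk}_tf$ has degree at most $d+C_0|\bk|$, and
\[
\|\bP_t^{\bk}f\|\prec(1+t)^{j/4},\qquad[\bP^{\bk}_tf]\prec(1+t)^{(j-3)/4}.
\]
\item On $\{h(0)=0\}$, the functions $(\bP_tW)^{\bk}$ and $D_y(\bP_tW)^{\bk}$ are polynomials of degree at most $C_0(1+|\bk|)$. Their norms are $\prec(1+t)^{(j+1)/4}$ and $\prec(1+t)^{(j-2)/4}$, respectively.
\end{enumerate}
\end{theorem}

\subsection{Truncation}
We return to the numerical values of the parameters.

\begin{lemma}\label{l:trunc}
The following bounds hold on $\cD$, for $0\le u\le T$.
\begin{enumerate}[label=(\alph*)]
\item There are functions $R_u$ with $R_0=0$ and $\partial_uR_u=\hat{\sL}R_u+e^{u\sT}\mathfrak F+\OO(N^{-10})$, such that
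\[
|R_u|\lesssim N^{1/2-3\kappa/4},\qquad\sum_y|D_yR_u|^2\lesssim N^{-3\kappa/2}(1+u)^{-1/2}.
\]
\item For each arc $I$ there are functions $f_u$ of $\eta$ with $f_0=|I|^{-1/2}\sum_{x\in I}\eta_x$ and $\partial_uf_u=\sL f_u+\OO(N^{-10})$, such that
\[
|f_u|\le\|p_u\eta\|+\OO(1),\qquad\int_0^T\sup_{\cD}\sum_y|D_yf_u|^2\,\dd u\lesssim1 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We work on the set obtained by doubling both bounds in $\cD$. It is translation invariant and contains all flips of elements of $\cD$. On it $Z\lesssim1$, and a polynomial of degree $d$ is at most $\OO(N^{d\delta_1})$ times its norm, by Lemma \ref{l:norm}. Compared with the bounds of Theorem \ref{t:orders} at order $\mathbf 0$, the term of order $\bk$ therefore carries the factor
\begin{equation}\label{eq:factor}
\e^k(|\lambda|T^{1/4})^jN^{C_0\delta_1(1+|\bk|)}\lesssim N^{-\kappa k-\delta_0j/4+\delta_0(1+|\bk|)/100}.
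\end{equation}
With a power of $N$ to spare, this is at most $N^{-\delta_0|\bk|/5}$ if $\bk\ne\mathbf 0$, and at most $N^{-3\kappa/4}$ if $k\ge1$.

Let $\Psi_u=W+Z\sum_{|\bk|\le K}\e^k\lambda^jF^{\bk}_u$, and let $\Psi_u^\circ$ be the same expression with only the terms $k=0$. Let $\mathscr O$ be one of $\sG-\partial_u$, $\frac\nu2\Delta-\partial_u$ and $D_y$. For a function $F$ of $(u,\eta)$, the quantity $Z^{-1}\mathscr O(W+ZF)$ is again a function of $(u,\eta)$. Apart from $\partial_uF$, it is an affine combination of $\OO(N)$ values of $F$ at flipped or translated configurations. The coefficients are analytic in $(\e,\lambda)$ near $0$, uniformly in $N$. By \eqref{eq:factor}, applying $\mathscr O$ and truncating at order $K$ thus commute up to $\OO(N^{2-\delta_0K/5})=\OO(N^{-10})$.

At $\e=0$ we have $\bP_uW=e^{u\nu\Delta/2}W$ by \eqref{eq:gartner}. Hence
\[
(\sG-\partial_u)\Psi_u=\OO(N^{-10}),\qquad(\tfrac\nu2\Delta-\partial_u)\Psi^\circ_u=\OO(N^{-10}).
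\]
The second equation gives $\Psi^\circ_u=e^{u\nu\Delta/2}W+\OO(N^{-8})$. Define
\[
R_u=e^{uv\nabla}\big(\Psi_u-e^{u\nu\Delta/2}W\big).
\]
The first equation gives the equation for $R_u$. Every term of $\Psi_u-\Psi_u^\circ$ has $k\ge1$. By Lemma \ref{l:local}(b), the coefficients $D_y(\bP_uW)^{\bk}$ are negligible except at $\OO(\ell_u)$ sites $y$. So Theorem \ref{t:orders}(b) and \eqref{eq:factor} give the two bounds of (a) for $\Psi_u-\Psi_u^\circ$. Averaging over translations preserves them.

For (b), put $f_u=e^{uv\nabla}\sum_{|\bk|\le K}\e^k\lambda^j\bP^{\bk}_uf_0$. The equation follows in the same way. The term of order $\mathbf 0$ is an average of translates of $f_0(p_u\eta)$, and \eqref{eq:hk3} bounds its gradients. For the other terms use Theorem \ref{t:orders}(a) and \eqref{eq:factor}. Their gradients are negligible at distance more than $\OO(\ell_u)$ from the ends of $I$, again by Lemma \ref{l:local}(b).
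\end{proof}

\subsection{Proof of Proposition \ref{p:bg}}
For $s\ge0$ define the corrector
\[
\Phi_s=\frac1T\int_0^Te^{(s-u\wedge s)\sT}R_{u\wedge s}\,\dd u .
\]
Apply $\hat{\sL}-\partial_s$ to the integrand. Up to $\OO(N^{-10})$, the result is $-e^{s\sT}\mathfrak F$ when $u>s$, and $-e^{s\sT}\mathfrak F+\partial_u(e^{(s-u)\sT}R_u)$ when $u<s$. Hence on $\cD$,
\[
(\hat{\sL}-\partial_s)\Phi_s=-e^{s\sT}\mathfrak F+\frac1Te^{(s-s\wedge T)\sT}R_{s\wedge T}+\OO(N^{-10}).
\]
Fix $t$ and $x$, and apply Dynkin's formula to $s\mapsto\tau_x\Phi_{t-s}(\hat h_s)$, stopped at $\ft$. Since $\Phi_0=0$, on $\{t\le\ft\}$ we obtain
\[
\Upsilon_t(x)=\OO\big(N^2T^{-1}N^{1/2-3\kappa/4}\big)+\text{martingale}.
\]
The first term is $\OO(N^{1/2-\kappa/2})$. By Jensen's inequality, $\sum_y|D_y\Phi_s|^2\lesssim N^{-3\kappa/2}((1+s)^{-1/2}+T^{-1/2})$ on $\cD$. So the martingale has bounded jumps and bracket $\OO(N^{1-\kappa})$. Now \eqref{eq:burk} and a union bound prove the claim at all integer times. Lemma \ref{l:Y} extends it to all $t\le\ft$, because $\Upsilon=W-Y$. \qed

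\section{Proofs of Propositions \ref{p:reg}, \ref{p:limit}, \ref{p:comp} and Corollary \ref{c:ladder}}\label{s:props}
\subsection{Proof of Proposition \ref{p:reg}}
The map $w_\mu$ is uniformly bi-Lipschitz on $[-BN^{1/2},BN^{1/2}]$, and $N^{1/2-\kappa/2}\le T^{1/4}$. So Lemma \ref{l:Y} and Proposition \ref{p:bg} give
\[
|h_s(x)-h_s(x')|\prec(|x-x'|+T^{1/2})^{1/2},
\]
uniformly in $s<\ft$. Summation by parts then gives $\|p_T\eta(s)\|_\infty\prec T^{-1/4}$. Using the first bound on arcs longer than $T^{1/2}$ and the second on shorter arcs, we get $\|p_T\eta(s)\|\prec1$.

Fix an integer $t$ and an arc $I$, and put $u=t\wedge T$. Apply Dynkin's formula to $f_{t-s}(\eta(s))$ for $s\in[t-u,t]$, with $f$ from Lemma \ref{l:trunc}(b). The stopped martingale has bounded jumps and bracket, so it is $\prec1$. A union bound gives $\|\eta(t)\|\prec1+\|p_u\eta(t-u)\|$ for all integers $t\le\ft$. The right side is $\prec1$: use \eqref{eq:smooth} if $t\le T$, and the previous paragraph otherwise. Lemma \ref{l:Y} covers non-integer times. \qed

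\subsection{Proof of Proposition \ref{p:limit}}
Lemma \ref{l:Y} and Kolmogorov's criterion, applied to the interpolation between integer times, give tightness and continuity of the limits.

Let $\varphi\in\mathscr C^\infty(\T)$ and $\varphi_s(x)=\varphi((x+vs)/N)$. Since $v\to0$ and $\nu\to1$, Taylor's formula gives
\[
(\partial_s+\sT^*)\varphi_s(x)=\tfrac12N^{-2}\varphi''\big((x+vs)/N\big)+\mathrm o(N^{-2}).
\]
Thus the drift of $N^{-3/2}\sum_x\varphi_s(x)Y_s(x)$ converges to that of the heat equation. By \eqref{eq:bracket}, its martingale part at time $N^2t$ has bracket
\begin{equation}\label{eq:qv}
N^{-3}\int_0^{N^2t\wedge\ft}\sum_x\varphi_s(x)^2Z_s(x)^2\big(1-\eta_x(s)\eta_{x+1}(s)+\mathrm o(1)\big)\dd s .
\end{equation}

We show that the term $\eta_x\eta_{x+1}$ can be dropped. Let $u=N^{\kappa/2}$ and $|\Lambda|\in\{2,4\}$. For every $r$, the function $P_r\eta_\Lambda$ is a convex combination of monomials of degree $|\Lambda|$. Duhamel's formula therefore gives $\|e^{u\sL}\eta_\Lambda-P_u\eta_\Lambda\|_\infty\lesssim uN^{-\kappa}\to0$. By Lemma \ref{l:ssep}(a), $P_u\eta_\Lambda\to0$ uniformly on $\cD$. Conditioning at time $s-u$, we obtain for fixed $L$ and $s\ge u$ that
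\[
\E\Big[\mathbf 1_{s<\ft}\Big(\frac1L\sum_{y=x+1}^{x+L}\eta_y(s)\eta_{y+1}(s)\Big)^2\Big]\le\frac1L+\mathrm o(1).
\]
The weight $\varphi_s^2Z_s^2$ is bounded and varies by $\mathrm o(1)$ over $L$ sites. Letting $N\to\infty$ and then $L\to\infty$ proves the claim.

By Proposition \ref{p:bg}, the bracket \eqref{eq:qv} now converges to $\int_0^{t\wedge\ft_\infty}\int_\T\varphi^2(1-\beta\mathbf Y)^2$. The martingales have bounded moments, so the martingale problem passes to the limit, in the right-continuous filtration of $(\mathbf Y_t,t\wedge\ft_\infty)$. Appendix \ref{a:she} identifies $\mathbf Y$ up to time $\ft_\infty$. \qed

\subsection{Proof of Proposition \ref{p:comp}}
\emph{Step 1: a short segment.} Allow flips only at $n\le2\log^2N+1$ consecutive bonds, and keep the notation $\sL$. We show that if $f$ is increasing with values in $[0,1]$ and $\fs_y(h)=1$ at one of these bonds, then the negative part of $D_ye^{\sL}f(h)$ is negligible.

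Call such a pair $(h,y)$ an \emph{edge}, and put $\dd f(h,y)=D_yf(h)$. Encode an edge by the word of the $n+1$ spins of the segment, with the pair $-+$ at $y,y+1$ replaced by a single letter $*$. The contribution of the bond $z$ to $\dd(\sL f)(h,y)$ is as follows.
\begin{itemize}
\item For $z=y$ it is $-(\mathfrak c_y(h)+\mathfrak c_y(h^y))\,\dd f(h,y)$.
\item For $z=y\pm1$ exactly one of two cases occurs. Either $z$ is a local minimum of $h^y$, and the contribution is $\mathfrak c_z(h^y)\,\dd f(h^y,z)$. Or $z$ is a local maximum of $h$, and it is $\mathfrak c_z(h)\,\dd f(h^z,z)$. In both cases the new word arises by exchanging $*$ with its neighbor.
\item For $|z-y|\ge2$ it is $\mathfrak c_z(h^y)\big(\dd f(h^z,y)-\dd f(h,y)\big)+\big(\mathfrak c_z(h^y)-\mathfrak c_z(h)\big)D_zf(h)$.
\end{itemize}
So $\dd\sL=(\mathcal M+\mathcal B)\dd$, where the matrix $\mathcal B$ collects the very last terms. The off-diagonal entries of $\mathcal M$ are nonnegative, and each exchange of two distinct adjacent letters has entry at least $1/4$. The entries of $\mathcal B$ are $\OO(N^{-\kappa})$. They vanish unless $|z-y|\le\mathfrak l+1$, in which case the two words differ by rearranging at most $\mathfrak l+2$ consecutive letters.

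Let $G=\mathcal M+Cn\,\mathrm{Id}$, with $C$ chosen so that the diagonal is at least $1$, and let $m=(\mathfrak l+2)^2$. The row sums of $G$ are $\OO(n)$. Entrywise, $|\mathcal B|\le\theta G^m$ with $\theta=C'N^{-\kappa}$. Expanding the exponentials gives the entrywise bound
\[
e^{G+\mathcal B}\ge2e^G-e^{G+\theta G^m}=\sum_{i\ge0}(2-a_i)\frac{G^i}{i!},\qquad a_i=\sum_{q\le i/m}\frac{\theta^q\,i!}{q!\,(i-mq)!}\le e^{\theta i^m}.
\]
The terms with $i\le i_0:=(\theta^{-1}\log2)^{1/m}$ are nonnegative. The negative part of the others is at most $e^{-i_0}\exp(eG+\theta(eG)^m)$, whose row sums are at most $e^{-i_0+\OO(n)}$. This is negligible. The claim follows because $\dd e^{\sL}f=e^{-Cn}e^{G+\mathcal B}\dd f$ and $0\le\dd f\le1$.

\emph{Step 2: the ring.} Construct the processes from $h$ and $h^y$ by thinning the same rate-one clocks. Divide the $\lfloor\log^2N\rfloor$ bonds on each side of $y$ into blocks of $2\mathfrak l+2$ bonds. With very high probability each side has a block whose clocks are silent during $[0,1]$. Choose the farthest such block on each side. The evolutions inside and outside these two blocks do not interact, and the outer evolution is the same for both processes. Given the two blocks and the outer clocks, the inner clocks retain their law. So Step 1 applies conditionally, and its conclusion holds on the ring.

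\emph{Step 3: coupling.} Let $h\le h'$. The dynamics commutes with vertical shifts, so we may lower $h'$ until it touches $h$. Then $h'$ is reached from $h$ by at most $N^2$ upward flips. Thus $e^{\sL}f(h)\le e^{\sL}f(h')$ up to a negligible error, uniformly over increasing $f$ with values in $[0,1]$. Strassen's theorem (Appendix \ref{a:prob}) couples the two heights at time $1$ so that they are ordered with very high probability. Repeat this $N^2$ times. \qed

\subsection{Proof of Corollary \ref{c:ladder}}
Parts (1) and (2) follow from Theorem \ref{t:main}. In part (3) we have $\mathfrak j(\sigma)=\frac32(1-\sigma^4)$, so $\sg_1=0$. Put $\mathfrak q=\fs_0^2\fd$. Then
\[
J_t^{2,0}(\sigma)=\frac{\sg_2}2(1-\sigma^2)+\frac1t\int_0^t\!\int_0^s\E^\sigma[A_1P_u\mathfrak q]\,\dd u\,\dd s .
\]
Let $H=\sum_x\eta_x\eta_{x+1}$, a formal sum that is used only in covariances with local functions. The constant and quadratic parts of $\fd$ telescope in $\sum_y\fs_y\fd_y$, and what remains is $\sum_x(\eta_x\eta_{x+2}-\eta_x\eta_{x+1})=SH$. Since $\fd$ does not involve $\eta_0,\eta_1$, a change of variables gives $\E^\sigma[A_1f]=-\operatorname{Cov}^\sigma(H,Sf)$. The inner integral above is therefore $\operatorname{Cov}^\sigma(H,\mathfrak q-P_s\mathfrak q)$.

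If $\Lambda$ has $n$ points and $b(\Lambda)$ adjacent pairs, then
\[
\operatorname{Cov}^\sigma(H,\eta_\Lambda)=2n\sigma^n(1-\sigma^2)+b(\Lambda)\sigma^{n-2}(1-\sigma^2)^2 .
\]
Under symmetric exclusion on $\Z$, the number $n$ is conserved and the mean of $b(\Lambda)$ tends to $0$. Summing over the monomials of $\mathfrak q$, we find that the inner integral tends to $-\frac12(1+9\sigma^2)(1-\sigma^2)^2$, coefficient by coefficient. The second derivative of this at $0$ is $-7$. Hence $\sg_2=-7$. \qed

\section{Tools for homogenization}\label{s:tools}
In this section and the next, $\delta_0\in(0,1)$ is arbitrary and all times are $\OO(N^{2-\delta_0})$.

\subsection{Polynomials and tensors}
For an $n$-linear form $F$ on $\R^{\T_N}$, let $\|F\|$ be its supremum over vectors with $\|\rho\|\le1$. For an $n$-tensor $\mathsf T$, let $\|\mathsf T\|_\pi=\sup_{\|F\|\le1}\langle F,\mathsf T\rangle$. This is the projective norm, and $\|\mathsf T\otimes\mathsf T'\|_\pi\le\|\mathsf T\|_\pi\|\mathsf T'\|_\pi$. For tensors, $\OO_*$ refers to this norm. A tensor is \emph{$\ell$-banded} if its entries are negligible unless all indices lie within $\OO(\ell)$ of each other.

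Let $G$ be any polynomial function of bounded degree on $\R^{\T_N}$, multilinear or not. Interpolation along rays and polarization give
\begin{equation}\label{eq:polar}
G(\rho)=\sum_n\langle G_n,\rho^{\otimes n}\rangle,\qquad\|G_n\|\lesssim\sup_{\|\rho\|\le1}|G(\rho)|,
\end{equation}
with symmetric forms $G_n$. This bounds $G$ and its derivatives at all real or complex vectors.

\begin{lemma}\label{l:norm}
\begin{enumerate}[label=(\alph*)]
\item For fixed $p$, we have $\E^\rho\|\eta\|^p\prec1$ if $\|\rho\|\le1$, and $P_t\|\cdot\|^p(\eta)\prec\|\eta\|^p$.
\item A polynomial of degree $d$ satisfies $|f(\eta)|\lesssim\|f\|\|\eta\|^d$. Conversely, $f=\OO_*(b)$ implies $\|f\|\prec b$.
\item An $\ell$-banded $n$-tensor with $n\ge2$ satisfies $\|\mathsf T\|_\pi\prec\ell^{n/2}\|\mathsf T\|_\infty$.
\item The norms $\|\cdot\|_d$ of $P_t$, $A_0$, $A_1$, $\nabla$ and $D_y$ are $\prec1$.
\end{enumerate}
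\end{lemma}
\begin{proof}
(a) There are at most $N^2$ arcs, so it suffices to bound all moments for one arc $I$. Under $\PP^\rho$ use independence. Under symmetric exclusion, $\sum_I(\eta(t)-p_t\eta)$ is the final value of a martingale with bounded jumps and bracket $\OO(|I|)$, by \eqref{eq:hk3}. Apply \eqref{eq:burk}.

(b) This follows from \eqref{eq:polar}, from $f(\rho)=\E^\rho f$, and from (a).

(c) Discard the negligible entries. Let $\zeta^2,\dots,\zeta^n$ be independent vectors of fair signs, and put
\[
\Theta_x=\sum_{x_2,\dots,x_n}\mathsf T(x,x_2,\dots,x_n)\,\zeta^2_{x_2}\cdots\zeta^n_{x_n}.
\]
Then $\mathsf T=\E[\Theta\otimes\zeta^2\otimes\dots\otimes\zeta^n]$. The variance of $\sum_I\Theta$ is at most a constant times
\[
\min(|I|,\ell)^2(|I|+\ell)\,\ell^{n-2}\|\mathsf T\|_\infty^2\lesssim|I|\,\ell^n\|\mathsf T\|^2_\infty .
\]
Its higher moments are comparable, by Khintchine's inequality applied $n-1$ times. So all moment norms of $\|\Theta\|$ are $\prec\ell^{n/2}\|\mathsf T\|_\infty$, and those of $\|\zeta^i\|$ are $\prec1$.

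(d) Only $A_0$ and $A_1$ need more than (a) and (b). Let $e_y$ denote the coordinate vectors. For signs $\zeta_y$,
\[
\sum_y\zeta_yD_yf(\eta)=\Big\langle f'(\eta),\,2\sum_y\zeta_y\fs_y(e_y-e_{y+1})\Big\rangle-\Big\langle f''(\eta),\,4\sum_y\zeta_y\fs_y^2\,e_y\otimes e_{y+1}\Big\rangle .
\]
The vector has norm at most $4$, and (c) applies to the tensor. Hence $\sum_y|D_yf|=\OO_*(\|f\|)$.
\end{proof}

\begin{lemma}\label{l:path}
Two heights $h,h'$ that agree outside a proper arc are joined by $\frac12\sum_{x\in\T_N}|h(x)-h'(x)|$ flips inside the arc, through configurations of norm at most $\max(\|\eta\|,\|\eta'\|)+4$.
\end{lemma}
\begin{proof}
Pass through the pointwise medians of $h-a$, $h'$ and $h+a$, for $a=0,2,4,\dots$. Taking medians does not increase the H\"older seminorm. To go from one median to the next, repeatedly raise a lowest site that is below its target, or lower a highest site that is above it. These moves are flips, and they stay within distance $2$ of a median.
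\end{proof}

\subsection{Coupling and locality}
Run two symmetric exclusion processes from $h$ and $h^y\ne h$. Their spins differ at two sites. Use common clocks, except on a bond joining these two sites, where the clocks are independent. The two sites then move as simple random walks until they annihilate. The heights differ by $2$ on the arc between them and agree elsewhere. The length $\omega_t$ of this arc is a symmetric walk started at $1$ and absorbed at $0$ and $N$. Thus
\begin{equation}\label{eq:couple}
\E\,\omega_t=1,\qquad\PP(0<\omega_t<N)\lesssim t^{-1/2}.
\end{equation}
For $g$ of degree $d$, Lemma \ref{l:path} gives $|D_yP_tg|\lesssim[g]\,\E[\omega_t\|\eta(t)\|^d]$. Since $\E\,\omega_t^{1+\delta}\le N^\delta$, H\"older's inequality and Lemma \ref{l:norm} give
\begin{equation}\label{eq:lip}
[P_tg]\prec[g].
\end{equation}

The factor $e^{-tv\nabla}$ in $\bP_t$ does not respect products. To account for this, define a product on formal series by
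\begin{equation}\label{eq:star}
F\star F'=e^{-tv\nabla}\big(e^{tv\nabla}F\cdot e^{tv\nabla}F'\big)=\sum_{a\ge0}\frac{(\mp tv)^a}{a!}\,\nabla^aF\,\nabla^aF' .
\end{equation}
The second expression comes from $\nabla(FF')=F\nabla F'+F'\nabla F\pm\nabla F\nabla F'$. It is finite at each order. Define cumulants $\mathbf C_t$ by the following sum over partitions:
\begin{equation}\label{eq:cum}
\bP_t(f_1\cdots f_n)=\sum_{\Pi}\ \mathop{\bigstar}_{E\in\Pi}\mathbf C_t(f_i:i\in E).
\end{equation}
They are $e^{-tv\nabla}$ applied to the ordinary cumulants of $e^{t\hat{\sL}}$. By M\"obius inversion, they are also $\star$-polynomials in the moments. Finally, put
\[
V_t=\bP_th(0)-h(0),\qquad u_t(\sigma)=\E^\sigma V_t,\qquad\bar V_t=V_t-u_t(0).
\]

\begin{lemma}\label{l:local}
Give the counterterms any values bounded by a power of $N$.
\begin{enumerate}[label=(\alph*)]
\item The operator $\bP^{\bk}_t$ raises degrees by at most $C_0|\bk|$. Each $V_t^{\bk}$ is a polynomial, and its coefficients are negligible unless $\Lambda\subseteq[-\ell_t/2,\ell_t/2]$. Up to negligible coefficients,
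\begin{equation}\label{eq:uJ}
u^{\bk}_t(\sigma)=t\big(J_t^{\bk}(\sigma)-v^{\bk}\sigma-c^{\bk}\big).
\end{equation}
\item Suppose that $|g|\le N^C(1+|h(0)|)^C$, and that $D_zg=0$ whenever $z$ is within $\ell_t$ of $y$. Then $D_y\bP^{\bk}_tg$ is negligible relative to the weight $(1+|h(0)|)^C$. The same holds for a product of two coefficients with times at most $t$.
\item For $n\ge2$, the tensor $\mathbf C^{\bk}_t(h(x_1),\dots,h(x_n))$ on $\T_N^n$ is $\ell_t$-banded.
\end{enumerate}
\end{lemma}
\begin{proof}
By Duhamel's formula, $\bP_t^{\bk}$ is a finite combination of time integrals of products
\begin{equation}\label{eq:dyson}
P_{t_0}B_1P_{t_1}\cdots B_mP_{t_m},\qquad m\le|\bk|,\quad\textstyle\sum_it_i=t,\quad B_i\in\{A_0,A_1,\nabla,\partial_{\mathrm h}\}.
\end{equation}
A simple random walk travels a fixed fraction of $\ell_t$ by time $t$ only with negligible probability.

(a) We have $P_t\eta_\Lambda=\E\,\eta_{\Lambda_t}$, where the points of $\Lambda_t$ follow the exchanges and are simple random walks. Each $B_i$ maps $\eta_\Lambda$ to a combination of $\OO(|\Lambda|)$ monomials within distance $\OO(1)$ of $\Lambda$, of degree at most $|\Lambda|+\OO(1)$. Also $V_t=\int_0^t\bP_s\sG h(0)\,\dd s$, and $\sG h(0)$ is local. This gives the claims on degree and support. It also shows that the computations on $\T_N$ and on $\Z$ differ negligibly. Translation invariance of $\PP^\sigma$ then gives \eqref{eq:uJ}.

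(b) Follow the set of sites $z$ at which $D_z$ is not negligible through the factors of \eqref{eq:dyson}. A factor $B_i$ enlarges it by $\OO(1)$, because $D_z$ commutes with all distant terms of $A_0$ and $A_1$. A factor $P_{t_i}$ enlarges it by an arbitrarily small fraction of $\ell_t$, by the coupling and Lemma \ref{l:path}. All other costs are powers of $N$.

(c) These cumulants are periodic in each variable, since $h(x+N)-h(x)$ is conserved. We may take $v=0$. If the points are not within $3n\ell_t$ of each other, they split into two groups at distance more than $2\ell_t$. Let $f$ and $f'$ be products of heights from the respective groups. Then
\[
\bP_t(ff')-\bP_tf\,\bP_tf'=\int_0^t\bP_{t-s}\sum_y\mathfrak c_y\,(D_y\bP_sf)(D_y\bP_sf')\,\dd s ,
\]
and this is negligible at each order by (b). So moments factorize between the groups, and the cumulant is negligible.
\end{proof}

\subsection{Symmetric exclusion}
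Let $\chi$ be a standard Gaussian vector in $\R^{\T_N}$. For a polynomial $f$, define
\begin{equation}\label{eq:Q}
Q_rf(\eta)=G(p_r\eta),\qquad G(\rho)=\E f(\rho+\mathrm i\,p_r\chi).
\end{equation}
The function $G$ is real, and its forms in \eqref{eq:polar} satisfy $\|G_n\|\prec\|f\|$. We regard $Q_rf$ as a function on $\{\pm1\}^{\T_N}$, hence as a polynomial. Part (a) below is a correlation bound of the kind studied in \cite{FPSV}.

\begin{lemma}\label{l:ssep}
Let $r\ge1$.
\begin{enumerate}[label=(\alph*)]
\item For $|\Lambda|=n$ fixed, $P_r\eta_\Lambda\prec r^{-n/4}\|\eta\|^n$.
\item For each $d$ there is $\upsilon>0$ with $\|P_r-Q_r\|_d\prec r^{-\upsilon}$.
\item We have $\|\nabla^aP_r\|_d\prec r^{-a/2}$, and $[P_rf]\prec r^{-3/4}$ if $\|f\|\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix $\eta$, and let $m_n(r)=\max_{|\Lambda|=n}|P_r\eta_\Lambda(\eta)|$. Apply \eqref{eq:couple} to the sets $\Lambda_t$ for time $r/2$. It shows that moving one point of $\Lambda$ to an adjacent free site changes $P_r\eta_\Lambda$ by $\OO(r^{-1/2}m_n(r/2))$.

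Let $0<b\le1/8$ and $L=\lceil r^{1/2-b}\rceil$. For $\Lambda=\{x_1,\dots,x_n\}$, choose disjoint arcs $I_i$ of length $L$ within $\OO(L)$ of $x_i$. Put $\phi_i=L^{-1/2}\mathbf 1_{I_i}$. Any set with one point in each arc is reached from $\Lambda$ by $\OO(L)$ moves. Averaging over these sets gives
\begin{equation}\label{eq:blocks}
P_r\eta_\Lambda=L^{-n/2}\,\E\prod_i\langle\phi_i,\eta(r)\rangle+\OO\big(r^{-b}m_n(r/2)\big).
\end{equation}
By Lemma \ref{l:norm}(a), $m_n(r)\prec L^{-n/2}\|\eta\|^n+r^{-b}m_n(r/2)$. Iterate this $\lceil n/b\rceil$ times and use $m_n\le1$. As $b$ is arbitrary, (a) follows.

(b) We first compare the expectation in \eqref{eq:blocks} with a Gaussian one. Put $u=r-s$ and $\psi^{ij}_u(y)=\nabla p_u\phi_i(y)\,\nabla p_u\phi_j(y)$, with forward differences. The martingales $\mathsf M_i(s)=\langle p_u\phi_i,\eta(s)\rangle$ have jumps $\OO(L^{-1/2})$ and bracket rates $\sum_y(1-\eta_y\eta_{y+1})\psi_u^{ij}(y)$. Let $\mathcal N(s)$ be an independent centered Gaussian vector with covariance
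\[
\int_0^{u}\sum_y\psi^{ij}_{u'}(y)\,\dd u'=\langle\phi_i,\phi_j\rangle-\langle p_u\phi_i,p_u\phi_j\rangle .
\]
Differentiate $\E\prod_i(\mathsf M_i(s)+\mathcal N_i(s))$ in $s$. Terms with three or more jump factors integrate to $\OO_*(L^{-1/2})$. The second-order terms cancel, except for $\sum_y\eta_y\eta_{y+1}\psi^{ij}_u(y)$ times factors whose $L^2$ norms are $\OO_*(1)$. The $\ell^1$ and $\ell^2$ norms of $\psi_u^{ij}$ are $\OO(L^{-1}(1+u)^{-1/2})$ and $\OO(L^{-1}(1+u)^{-3/4})$. So (a) gives
\[
\Big\|\sum_y\eta_y(s)\eta_{y+1}(s)\psi^{ij}_u(y)\Big\|_{L^2}=\OO_*\Big(L^{-1}(1+u)^{-3/4}+L^{-1}(1+u)^{-1/2}(1+s)^{-1/4}\Big).
\]
The total error is $\OO_*(L^{-1/2}+L^{-1}r^{1/4})=\OO_*(r^{-1/8})$.

The Gaussian moment involves only means and off-diagonal covariances. After multiplication of each variable by $L^{-1/2}$, these are $p_r\eta(x_i)+\OO_*(r^{-1/4-b})$ and $-p_{2r}(x_i-x_j)+\OO(r^{-1/2-b})$. Take $b=1/(8n)$. Then \eqref{eq:blocks} and (a) give, for some $\upsilon>0$,
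\[
P_r\eta_\Lambda=Q_r\eta_\Lambda+\OO_*(r^{-n/4-\upsilon}).
\]
The same estimate follows for cumulants at distinct sites. Those of $Q_r$ are $p_r\eta$ at first order, $-p_{2r}(x-y)$ at second order, and zero beyond. The first cumulants agree exactly. The differences of the higher ones, set to zero on the diagonals, are $\ell_r$-banded by Lemma \ref{l:local}(c). By Lemma \ref{l:norm}(c) they are $\OO_*(r^{-\upsilon})$ as tensors. The forms $f_n$ of a multilinear polynomial vanish on the diagonals. Expanding the moments into cumulants and pairing with $f_n$ proves (b).

(c) We may assume that $r$ is large. Let $s=r/m$ for a large fixed $m$, and let $\mathcal E=P_s-Q_s$. Then
\[
P_r=\sum_{i=0}^{m-1}P_{(m-1-i)s}Q_s\mathcal E^i+\mathcal E^m .
\]
The last term is $\prec r^{-m\upsilon}$. By \eqref{eq:Q}, \eqref{eq:hk2} and the Leibniz rule, $Q_s$ satisfies both claimed bounds. They pass through the factor on the left, since $\nabla$ commutes with it and \eqref{eq:lip} holds.
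\end{proof}

\section{Proof of Theorem \ref{t:orders} and Proposition \ref{p:const}}\label{s:rg}
We first construct $\sg_k$ and $\sv_{k,j}$ so that, for all $d$,
\begin{equation}\label{eq:ind}
\|\bP_t^{\bk}\|_d\prec(1+t)^{j/4}.
\end{equation}
The constants $\mathsf c_{k,j}$ play no role here. We use induction on $|\bk|$, treating $(0,1)$ before $(1,0)$. Order $\mathbf 0$ is Lemma \ref{l:norm}(d). Once \eqref{eq:ind} holds up to order $\bk$, so does
\begin{equation}\label{eq:indgrad}
\|\nabla^a\bP_t^{\bk}\|_d\prec(1+t)^{j/4-a/2}.
\end{equation}
Indeed, write $\bP_t=(\bP_{t/m})^m$ with $m=|\bk|+1$. Each term of order $\bk$ has a factor of order $\mathbf 0$. Move $\nabla^a$ onto it and use Lemma \ref{l:ssep}(c).

Now fix $\bk=(k,j)\ne\mathbf 0$ and $d\ge1$, and assume that all preceding orders are done. Let $\theta=(\sg,\sv)$ be trial values for the counterterms of order $\bk$. We require $\sg=0$ unless $j=0$, and $\sv=0$ unless $j\le1$. Write $X_t[\theta]$ for $\bP_t^{\bk}$ with these values. Then
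\begin{align}
X_t[\theta]&=X_t[0]+\sg\,\bP_t^{(0,1)}-\sv\,t\nabla P_t,\label{eq:affX}\\
u_t^{\bk}[\theta](\sigma)&=u_t^{\bk}[0](\sigma)+t\big(\tfrac12\sg(1-\sigma^2)-\sv\sigma\big).\label{eq:affu}
\end{align}
All values of $\theta$ used below are bounded by a power of $N$.

\subsection{One step in scale}
Let $t\ge1$ and $I=[-\ell_t,\ell_t]$. Suppose that a polynomial $U$ is supported in $I$ up to negligible terms. Evaluating at $\rho\mathbf 1_I$, whose norm is at most $2\|\rho\|$, we get
\begin{equation}\label{eq:far}
\|U-U(0)\|\prec\|U-\tau_{3\ell_t}U\| .
\end{equation}
For $U=V^{\bk}_t$, the difference on the right is $X_t(h(0)-h(3\ell_t))$. Hence
\begin{equation}\label{eq:V}
\|\bar V_t^{\bk}\|\prec t^{1/4}\|X_t\|_d,\qquad\partial_\sigma^iu^{\bk}_t(0)\prec t^{(i+1)/4}\|X_t\|_d\quad(i\ge1).
\end{equation}
The second bound follows from the first, because $\|\mathbf 1_I\|\prec t^{1/4}$.

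\begin{lemma}\label{l:step}
Let $q\in\{1,2,3\}$, and suppose that $\partial^i_\sigma u_t^{\bk}(0)=0$ for $1\le i<q$. There is $\upsilon=\upsilon(d,\bk)\in(0,\frac14]$ such that, for $r\ge t\ge1$,
\[
\|P_rX_tP_r\|_d\prec\big((t/r)^{(1+q)/4}+t^{-\upsilon}\big)\|X_t\|_d+t^{j/4}+|\sv| .
\]
\end{lemma}
\begin{proof}
Put $\mathsf x=\|X_t\|_d$ and $\mathsf e=t^{j/4}+|\sv|$. Let $\|f\|\le1$, and let $g=Q_rf=G(p_r\eta)$. By Lemma \ref{l:ssep}(b), both factors $P_r$ may be replaced by $Q_r$ at cost $t^{-\upsilon}\mathsf x$. By \eqref{eq:Q} and \eqref{eq:polar}, it then suffices to bound $\E^\rho X_tg$ for $\rho=p_r\rho'$ with $\|\rho'\|\le1$.

\emph{Step 1: the terms linear in the top order.} Let $\mathbf M_n=\bP_t\eta^{\otimes n}$ for $n\le d$, and let $\mathbf K_n$ be the tensor $\mathbf C_t(\eta_{x_1},\dots,\eta_{x_n})$. If $\|F\|\le1$, the polynomial $\langle F,\eta^{\otimes n}\rangle$ has norm $\prec1$. So $\mathbf M^{\bk}_n=\OO_*(\mathsf x)$. By \eqref{eq:indgrad}, $\nabla^a\mathbf M_n^{\bk'}=\OO_*(t^{j'/4-a/2})$ at each lower order $\bk'=(k',j')$.

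In \eqref{eq:star} each factor $t$ comes with two gradients. The lower coefficients of $\mathbf K_n$ therefore obey the same bounds, and $\mathbf K_n^{\bk}=\OO_*(\mathsf x+\mathsf e)$. From \eqref{eq:cum},
\begin{equation}\label{eq:linear}
\mathbf M_n^{\bk}=\sum_\Pi\sum_{E\in\Pi}\mathbf K_{|E|}^{\bk}\otimes\bigotimes_{E'\in\Pi\setminus\{E\}}\mathbf K^{\mathbf 0}_{|E'|}+\OO_*(\mathsf e),
\end{equation}
where each factor occupies the indices in its block.

\emph{Step 2: cumulants with $n\ge2$.} At order $\bk$ or $\mathbf 0$, the tensor $\mathbf K_n$ is the gradient in every variable of the height cumulant $\mathbf H_n$, which is $\ell_t$-banded. Fix $(x_i)$ in the band, and put $x'_i=x_i+Ci\ell_t$ with $C$ large. By Lemma \ref{l:local}(c), $\mathbf H_n(x_1,\dots,x_n)$ differs negligibly from the cumulant of the increments $h(x_i)-h(x_i')$. Thus $\|\mathbf H_n\|_\infty\prec t^{n/4}\|\mathbf K_n\|_\pi$. Sum by parts in every variable and use \eqref{eq:hk1}. This gives
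\[
\|p_r^{\otimes n}\mathbf K_n\|_\infty\prec r^{-1/2}(t^{1/2}/r)^{n-1}\,t^{n/4}\|\mathbf K_n\|_\pi .
\]
The tensor on the left is $\ell_r$-banded. By Lemma \ref{l:norm}(c),
\[
\|p_r^{\otimes n}\mathbf K_n\|_\pi\prec(t/r)^{3n/4-1/2}\|\mathbf K_n\|_\pi\le(t/r)\|\mathbf K_n\|_\pi .
\]
So only the partition into singletons remains in \eqref{eq:linear}. Since $\mathbf K^{\mathbf 0}_1=p_t\eta$, we get
\begin{equation}\label{eq:single}
X_tg=\sum_nn\big\langle G_n,\ p_r\mathbf K_1^{\bk}\otimes(p_{r+t}\eta)^{\otimes(n-1)}\big\rangle+\OO_*\big((t/r)\mathsf x+\mathsf e\big).
\end{equation}

\emph{Step 3: the mean.} Put $U=\bar V^{\bk}_t$, so that $\mathbf K^{\bk}_1(x)=\tau_xU-\tau_{x-1}U$. Call a complex profile $\varrho$ \emph{slow} if $\|\varrho\|_\infty\lesssim r^{-1/4}$ and $\|\nabla\varrho\|_\infty\lesssim r^{-3/4}$. By \eqref{eq:hk2}, $\rho$ is slow. For a slow profile, $\|(\varrho-\varrho_0)\mathbf 1_I\|\prec(t/r)^{3/4}$. So \eqref{eq:V} and the hypothesis give
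\begin{equation}\label{eq:slow}
|U(\varrho)|\prec|u^{\bk}_t(\varrho_0)-u_t^{\bk}(0)|+(t/r)^{3/4}t^{1/4}\mathsf x\prec(t/r)^{q/4}t^{1/4}\mathsf x .
\end{equation}

Now consider the joint cumulant under $\PP^\rho$ of $\tau_xU$ and $p_{r+t}\eta(y_1),\dots,p_{r+t}\eta(y_m)$, where $m\ge0$. Exponential tilting preserves product measures. This cumulant therefore equals $\partial_{z_1}\cdots\partial_{z_m}\tau_xU(\rho^z)$ at $z=0$, where
\[
\rho^z=\frac{\rho+\tanh\vartheta}{1+\rho\tanh\vartheta},\qquad\vartheta=\sum_iz_i\,p_{r+t}(y_i-\cdot).
\]
The profile $\rho^z$ is slow when all $|z_i|$ are at most a small multiple of $r^{1/4}$. By \eqref{eq:slow} and Cauchy's estimate, the cumulant is $\prec r^{-m/4}(t/r)^{q/4}t^{1/4}\mathsf x$. It is negligible unless every $y_i$ is within $\OO(\ell_r)$ of $x$.

Let $\mathsf T_m$ be the joint cumulant tensor of $p_r\mathbf K_1^{\bk}$ and $m$ copies of $p_{r+t}\eta$. It is obtained by applying a gradient and $p_r$ in the variable $x$, which gains $r^{-1/2}$ in the supremum norm. Use Lemma \ref{l:norm}(c) if $m\ge1$, and \eqref{eq:hk2} if $m=0$. In both cases,
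\[
\|\mathsf T_m\|_\pi\prec r^{(m+1)/4}\,r^{-1/2}\,r^{-m/4}(t/r)^{q/4}t^{1/4}\mathsf x=(t/r)^{(1+q)/4}\mathsf x .
\]
The $\PP^\rho$-mean of the tensor in \eqref{eq:single} is a bounded sum of permutations of $\mathsf T_m\otimes\E^\rho(p_{r+t}\eta)^{\otimes(n-1-m)}$. The last factor has norm $\prec1$. This proves the lemma.
\end{proof}

\subsection{Choosing the counterterms}
Let $q=\max(3-j,1)$. By \eqref{eq:affu}, for each $t$ there is a unique $\theta(t)=(\sg(t),\sv(t))$ for which the hypothesis of Lemma \ref{l:step} holds. By \eqref{eq:affu} and \eqref{eq:V}, whenever $\|X_t[\theta]\|_d\prec t^{j/4}b$ we have
\begin{equation}\label{eq:adjust}
\sg(t)-\sg\prec t^{-1/4}b,\qquad\sv(t)-\sv\prec t^{(j-2)/4}b,\qquad\|X_t[\theta(t)]\|_d\prec t^{j/4}b .
\end{equation}
The last bound uses \eqref{eq:affX}, Lemma \ref{l:ssep}(c) and, when $j=0$, the order $(0,1)$. In all cases $|\theta(t)-\theta|\prec t^{-1/4}b$, since $\sv(t)=\sv=0$ for $j\ge2$.

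Fix $\delta>0$ and a power of two $M\asymp N^\delta$. For dyadic $t$, put
\[
b(t)=t^{-j/4}\|X_t[\theta(t)]\|_d+M^{|\bk|}\big(1+|\theta(t)|\big).
\]
Let $t_*=M^{|\bk|/\upsilon}$. By \eqref{eq:dyson} and Lemma \ref{l:norm}(d), $\|X_t[0]\|_d\prec t^{|\bk|}$. With \eqref{eq:adjust}, this gives $b(t)\prec N^{C\delta}$ for $t\le Mt_*$, where $C$ does not depend on $\delta$.

Let $t\ge t_*$ and take $\theta=\theta(t)$. Expanding $\bP_{Mt}=(\bP_t)^M$ gives
\[
X_{Mt}=\sum_{i=0}^{M-1}P_{it}X_tP_{(M-1-i)t}+\text{products of lower coefficients}.
\]
There are $\OO(M^{|\bk|})$ products. After adjacent factors of order $\mathbf 0$ are merged, each has boundedly many factors, so its norm is $\prec t^{j/4}$. The two end terms of the sum are $\prec\|X_t\|_d$. To the others apply Lemma \ref{l:step} with $r=t\min(i,M-1-i)$. We have $\sum_{i\le M}i^{-(1+q)/4}\prec M^{j/4}$ and $Mt^{-\upsilon}\le1$. Therefore
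\[
\|X_{Mt}[\theta(t)]\|_d\prec M^{j/4}\|X_t[\theta(t)]\|_d+M^{|\bk|}\big(t^{j/4}+|\theta(t)|\big)\prec(Mt)^{j/4}b(t).
\]
Since $M^{|\bk|}t^{-1/4}\le1$, \eqref{eq:adjust} gives $b(Mt)\prec b(t)$. Any dyadic time is reached in $\OO(1/\delta)$ such steps, so $b(t)\prec N^{C\delta}$ throughout. As $\delta$ is arbitrary,
\begin{equation}\label{eq:running}
\|X_t[\theta(t)]\|_d\prec t^{j/4}\qquad\text{for dyadic }t.
\end{equation}

The semigroup property now gives $\|X_{2t}[\theta(t)]\|_d\prec t^{j/4}$. By \eqref{eq:adjust},
\[
\sg(2t)-\sg(t)\prec t^{-1/4},\qquad\sv(2t)-\sv(t)\prec t^{(j-2)/4}.
\]
By \eqref{eq:uJ}, $\theta(t)$ differs negligibly from the value defined by $J_t^{\bk}$ on $\Z$, which does not depend on $N$. Take $N=2t$. The values on $\Z$ then satisfy the last bounds with a loss of an arbitrarily small power of $t$. So they converge along dyadic times, at the same rates. Their limits are the constants $\sg_k$ and $\sv_{k,j}$ of Proposition \ref{p:const}. For $\bk=(0,1)$ we have $J^{0,1}_t=\frac12(1-\sigma^2)$, so $\sv=0$, in agreement with Section \ref{s:formal}.

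By \eqref{eq:affX} and these rates, \eqref{eq:running} remains true with the limiting counterterms. A general time is a sum of $\OO(\log N)$ dyadic times and a remainder below $1$. Expanding the corresponding product of semigroups costs a power of $\log N$. This proves \eqref{eq:ind} and completes the induction.

It remains to choose $\mathsf c_{k,j}$. By \eqref{eq:V}, $\|\bar V_t^{\bk}\|\prec(1+t)^{(j+1)/4}$; at order $\mathbf 0$ this is a heat kernel estimate. We have $V_{t+s}=V_t+\bP_tV_s$. The measure $\PP^0$ is invariant for $P_t$, and all other coefficients of $\bP_t$ annihilate constants. Hence
\begin{equation}\label{eq:add}
u^{\bk}_{t+s}(0)-u_t^{\bk}(0)-u_s^{\bk}(0)\prec(1+t+s)^{(j+1)/4}.
\end{equation}
For $j\le2$ it follows as above that $J_t^{\bk}(0)$ converges along dyadic times, with error $\prec t^{(j-3)/4}$. This completes the proof of Proposition \ref{p:const}. For $k=0$ the limits agree with the coefficients of $c_0$, since $J_t=\frac\lambda2(1-\sigma^2)$ when $\e=0$. With these constants,
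\begin{equation}\label{eq:u0}
u^{\bk}_t(0)\prec(1+t)^{(j+1)/4}
\end{equation}
for dyadic $t$. For $j\ge3$, \eqref{eq:u0} follows by summing \eqref{eq:add} over dyadic scales. In both cases \eqref{eq:add} extends it to all $t$.

\subsection{The effect of one flip}
We prove the second bound of Theorem \ref{t:orders}(a) by induction on $|\bk|$. Order $\mathbf 0$ is Lemma \ref{l:ssep}(c), and the case $t\le2$ is Lemma \ref{l:norm}(d). Put $s_i=2^{-i}t$, and choose $m$ with $s_m\in[1,2)$. Repeated halving gives
\begin{equation}\label{eq:halve}
\bP^{\bk}_t=\sum_{i=1}^mB_{s_i}P_{t-2s_i}+\bP^{\bk}_{s_m}P_{t-s_m},\qquad B_s=\sum_{\substack{\bk'+\bk''=\bk\\ \bk''\ne\mathbf 0}}\bP_s^{\bk'}\bP_s^{\bk''}.
\end{equation}
Let $\mathcal A$ be $B_s$ with $s=s_i$, or $\bP_s^{\bk}$ with $s=s_m$. By the induction hypothesis and \eqref{eq:ind},
\begin{equation}\label{eq:A}
[\mathcal Ag]\prec s^{(j-3)/4}\|g\| .
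\end{equation}
This bounds the term $i=1$ of \eqref{eq:halve}.

We claim that also $[\mathcal Ag]\prec s^{j/4}[g]$ when $\|g\|\prec1$. Fix $y$. Let $\eta'$ be obtained by permuting uniformly the spins within $2\ell_s$ of $y$, and put $\bar g(\eta)=\E g(\eta')$. This does not raise the degree. By Lemma \ref{l:local}(b), $D_y\mathcal A\bar g$ is negligible. By Hoeffding's inequality for sampling without replacement, all moment norms of $\|\eta'\|$ are $\prec\|\eta\|$. The two heights agree outside the permuted arc, and inside it they differ by $\OO(\ell_s^{1/2}(\|\eta\|+\|\eta'\|))$. Lemma \ref{l:path} thus gives $\|g-\bar g\|\prec s^{3/4}[g]$. Applying \eqref{eq:A} to $g-\bar g$ proves the claim.

In every other term of \eqref{eq:halve}, the last factor is $P_r$ with $r\ge t/2$. Lemma \ref{l:ssep}(c) and the claim bound each of these $\OO(\log N)$ terms by $t^{(j-3)/4}$. This proves Theorem \ref{t:orders}(a).

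\subsection{Functions of the height}
We prove Theorem \ref{t:orders}(b). For $t\le1$ the bounds follow from the same argument with $t$ replaced by $1$ on the right, so let $t\ge1$. Say that a formal series $F$ has \emph{size} $b$ if, on $\{h(0)=0\}$,
\[
D_y^i\nabla^aF^{\bk}=\OO_*\big(t^{\,b+j/4-a/2-3i/4}\big)\qquad\text{for all }\bk,\ a\ge0,\ i\in\{0,1\},
\]
uniformly in $y$. By \eqref{eq:star} and the Leibniz rules, sizes add under $\star$. Let $f$ be a polynomial with $\|f\|\prec t^b$. Then $\bP_tf$ has size $b$: write $\nabla^a\bP_t=\bP_{t/2}\nabla^a\bP_{t/2}$, and use part (a) and \eqref{eq:indgrad}.

The series $\bP_th(0)$ has size $1/4$. At order $\mathbf 0$ this follows from Appendix \ref{a:hk}. At other orders and for $i=0$, apply \eqref{eq:far} to $\nabla^aV_t^{\bk}$. Its constant term vanishes if $a\ge1$, and it is bounded by \eqref{eq:u0} if $a=0$. For $i=1$, choose $x$ with $|x|\le6\ell_t$ at distance more than $2\ell_t$ from $y$. By Lemma \ref{l:local}(b), we may replace $h(0)$ by the polynomial $h(0)-h(x)$, whose norm is $\prec t^{1/4}$.

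Let $n\ge2$. By Lemma \ref{l:local}(c), the $n$-th cumulant of $h(0)$ differs negligibly from the joint cumulant of the increments $h(0)-h(Ci\ell_t)$, $1\le i\le n$. That cumulant is a $\star$-polynomial in moments of these increments, so it has size $n/4$. By \eqref{eq:cum}, $\bP_t(h(0)^n)$ has size $n/4$ as well. Now
\[
W=\sum_{n\ge1}\frac{(-\mu)^{n-1}}{n!}h(0)^n,
\]
and $\mu$ is divisible by $\lambda$. So $\bP_tW$ has size $1/4$.

Finally, $\partial_tF_t=Z^{-1}\sG W+Z^{-1}\sG(ZF_t)$ and $F_0=0$. The first term is local. The operator $Z^{-1}\sG Z$ equals $S$ at order $\mathbf 0$, and each other coefficient raises degrees by a bounded amount. The operation $F\mapsto Z^{-1}D_y(W+ZF)$ raises them by at most $2$. This gives the degree bounds. Lemma \ref{l:norm}(b) converts the size into the stated norm bounds. \qed

\appendix
\section{Standard estimates}
\subsection{The heat kernel}\label{a:hk}
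For $1\le t\lesssim N^2$ and fixed $a\ge0$, the random walk kernel satisfies
\begin{equation}\label{eq:hk1}
\sum_x\big(1+|x|t^{-1/2}\big)|\nabla^ap_t(x)|\lesssim t^{-a/2},\qquad\|\nabla^ap_t\|_\infty\lesssim t^{-(a+1)/2}.
\end{equation}
Summation by parts then gives, for vectors $\rho$,
\begin{equation}\label{eq:hk2}
\begin{gathered}
\|\nabla^ap_t\rho\|\lesssim t^{-a/2}\|\rho\|,\qquad\|\nabla^ap_t\rho\|_\infty\lesssim t^{-1/4-a/2}\|\rho\|,\\
\|\nabla p_t\rho\|\lesssim t^{-1/4}\|\rho\|_\infty,\qquad\|\nabla p_te_y\|\lesssim t^{-3/4}.
\end{gathered}
\end{equation}
Also $\|p_t\rho\|\le\|\rho\|$. The energy identity and \eqref{eq:hk1} give
\begin{equation}\label{eq:hk3}
\int_0^\infty\|\nabla p_s\mathbf 1_I\|_{\ell^2}^2\,\dd s\le|I|,\qquad\int_0^t\|p_s\|_{\ell^2}^2\,\dd s\lesssim t^{1/2}.
\end{equation}
Up to constants, \eqref{eq:hk3} also holds for $e^{s\sT}=e^{sv\nabla}p_{\nu s}$.

\subsection{Two probabilistic facts}\label{a:prob}
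Let $\mathsf M$ be a martingale started at $0$, with jumps at most $b$ and predictable bracket at most $b^2$. Burkholder's inequality \cite{Bu} gives
\begin{equation}\label{eq:burk}
\|\mathsf M_t\|_{L^p}\le C_p\,b\qquad(p<\infty).
\end{equation}
We use Strassen's theorem \cite[Theorem 11]{St} in the following form. Let $m,m'$ be probability measures on a countable partially ordered set, with $m(U)\le m'(U)+a$ for every increasing set $U$. Then they have a coupling that is ordered with probability at least $1-a$.

\subsection{The limit equation}\label{a:she}
Equation \eqref{eq:she} has a continuous solution, which is pathwise unique up to any stopping time \cite{W}. If $1-\beta\mathbf W$ is positive initially, it stays positive, and ordered data give ordered solutions \cite{Mu}. So two solutions of \eqref{eq:kpz} with the same noise stay within the uniform distance of their data.

Suppose that $\mathbf Y$ is continuous and that $\ft_\infty$ is a stopping time. Suppose that, for each smooth $\varphi$, the process $\langle\mathbf Y_t,\varphi\rangle-\frac12\int_0^t\langle\mathbf Y_s,\varphi''\rangle\dd s$ is a martingale with bracket $\int_0^{t\wedge\ft_\infty}\int_\T\varphi^2(1-\beta\mathbf Y)^2$. Then $\mathbf Y$ solves \eqref{eq:she} up to $\ft_\infty$ on an extended probability space. The noise is obtained as in \cite{KS}: divide the martingale measure by its coefficient, and use an independent noise where that coefficient vanishes.

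\end{document}
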